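\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The planar body of least drag]{Pironneau's overdetermined problem and the planar body of least drag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K\subset\R^2$ be a Lipschitz body at rest in a Stokes flow. We prove that the vorticity has constant modulus almost everywhere on $\partial K$ if and only if $K$ is homothetic to the lens found by Richardson in 1995. We also prove that this lens is the unique minimizer of the drag among all compact connected sets of given area. The same method determines the stiffest single hole in an elastic plate, for every remote stress whose principal values have opposite signs. All these shapes have corners. Our starting point is the approach of Dong and Zhang to Serrin's theorem through nontangential limits.
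\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset\R^2=\mathbb C$ be a \emph{body}, that is, a compact connected set of positive area whose complement $\Omega$ is connected. We call $K$ \emph{Lipschitz} if it is the closure of a Lipschitz domain. The stream function of the Stokes flow past $K$ solves
\begin{equation}\label{state}
\Delta^2\psi=0\ \text{ in }\Omega,\qquad \psi=|D\psi|=0\ \text{ on }\partial K,\qquad D^2(\psi-Q)\in L^2\ \text{ near infinity},
\end{equation}
where $z=x+iy$ and
\begin{equation}\label{Qdrag}
Q(z)=y\log|z|.
\end{equation}
The boundary condition means that $\eta\psi\in W_0^{2,2}(\Omega)$ for every $\eta\in C_c^\infty(\R^2)$. The \emph{equivalent radius} $a(K)>0$ is defined by the expansion
\begin{equation}\label{radius}
\psi=y\Big(\log\frac{|z|}{a(K)}-\frac12\Big)+\beta x+O(\log|z|)\quad\text{as }z\to\infty,
\end{equation}
with $\beta\in\R$. For a disk it is the radius. At low Reynolds number, minimizing the drag of a cylinder with cross-section $K$ amounts to minimizing $a(K)$; see \cite{R}. A smooth minimizer of given area must satisfy the overdetermined condition
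\begin{equation}\label{over}
|\omega|=\cc\quad\text{on }\partial K,\qquad\text{where }\omega=\Delta\psi
\end{equation}
and $\cc$ is a constant. For a Lipschitz body we require \eqref{over} almost everywhere, in the sense of nontangential limits. These limits exist by Lemma~\ref{NT}.

\subsection{Pironneau's problem in rough domains}
In 1973, Pironneau \cite{P} asked:\\
{\it Which body of given volume has the least drag in Stokes flow?}\\
He derived \eqref{over} in three dimensions, and Bourot \cite{B} computed an axisymmetric candidate numerically. In the plane, Richardson \cite{R} used \eqref{over} to find an explicit lens with two corners. Its equivalent radius is $0.88876$ times that of the disk of the same area.

Condition \eqref{over} is only a necessary condition, and Lamboley and Nahon \cite[Section 1.2]{LN} list Richardson's lens as the conjectured optimum. They prove partial regularity for a related fourth order free boundary problem, in which corners of the same angle occur. More recently, De Philippis, Hirsch and Nahon \cite{DHN} proved that minimizers of the relaxed drag problem in dimension at least three are Lipschitz, so that their zero sets are closed optimal bodies. See also \cite{BCGN} for existence under Navier boundary conditions, and \cite{HD} for computations in a channel. To our knowledge, neither the global minimality of the lens nor the uniqueness of solutions to \eqref{over} has been proved. One difficulty is that \eqref{over} does not prescribe the sign of $\omega$, which could a priori be any measurable function.

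Put $\Lambda(k)=2k\cosh2k-\sinh2k$, and let $\lambda_1<\lambda_2<\cdots$ be the positive roots of $\tan2\lambda=2\lambda$. Thus $j\pi<2\lambda_j<j\pi+\frac\pi2$ and $2\lambda_1\approx1.43\pi$. We describe the lens as the set $K_*$ enclosed by the curves $p\mapsto X(p)\pm iY(p)$, $p\in\R$, where
\begin{equation}\label{lens}
X(p)=-\int_\R\frac{k\sinh k}{\Lambda(k)}\sin kp\,dk,\qquad
Y(p)=\int_\R\frac{\Lambda(k/2)}{\Lambda(k)}\cos kp\,dk.
\end{equation}
Two sets are \emph{homothetic} if they differ by a translation and a positive dilation.

\begin{thm}\label{main}
Let $Q$ be given by \eqref{Qdrag}. The set $K_*$ is a Lipschitz body with two corners of interior angle $2\pi-2\lambda_1$, and the following hold.
\begin{enumerate}[(i)]
\item A Lipschitz body satisfies \eqref{over} if and only if it is homothetic to $K_*$.
\item Every body $K$ satisfies
$$\frac{a(K)}{\sqrt{|K|}}\ge\frac{a(K_*)}{\sqrt{|K_*|}},$$
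with equality if and only if $K$ is homothetic to $K_*$.
\end{enumerate}
\end{thm}

Part (ii) assumes no regularity or symmetry. It covers all compact connected sets of positive area, since filling in holes increases the area and does not change the exterior flow.

\subsection{Optimal cavities under shear}
Now take $s,t\in\R$ and
\begin{equation}\label{Qhole}
Q(z)=\frac s4|z|^2+\frac t4\re z^2.
\end{equation}
Then $\psi$ is the Airy function of an isotropic plate with a traction-free hole $K$ and remote principal stresses $(s\pm t)/2$. Up to a material constant, the hole increases the compliance by
$$\mathcal E(K)=s^2|K|+\int_\Omega(\omega-s)^2.$$
Condition \eqref{over} now says that the hoop stress has constant modulus.

For $|s|>|t|$, a suitable ellipse has $\omega\equiv s$ \cite{C}, and so minimizes $\mathcal E(K)/|K|$. The case $|s|<|t|$ was studied by Vigdergauz and Cherkaev \cite{VC} and by Cherkaev, Grabovsky, Movchan and Serkov \cite{CGMS}. From the optimality condition and numerical computation they obtained curved quadrilaterals. We know of no earlier proof of the existence, uniqueness or global minimality of these shapes.

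\begin{thm}\label{main2}
Let $Q$ be given by \eqref{Qhole} with $|s|<|t|$. There is a Lipschitz body $K_{s,t}$, symmetric in both axes and bounded by four analytic arcs meeting at interior angles $2\pi-2\lambda_1$, with the following properties.
\begin{enumerate}[(i)]
\item A Lipschitz body satisfies \eqref{over} if and only if it is homothetic to $K_{s,t}$.
\item Every body $K$ satisfies
$$\frac{\mathcal E(K)}{|K|}\ge\frac{\mathcal E(K_{s,t})}{|K_{s,t}|},$$
with equality if and only if $K$ is homothetic to $K_{s,t}$.
\end{enumerate}
\end{thm}

\begin{rem}
We indicate where the ingredients come from.
\begin{enumerate}
\item Dong and Zhang \cite{DZ} observed that a bound for the nontangential maximal function turns an almost everywhere boundary condition into a sharp interior bound and a Pohozaev identity. Lemmas~\ref{NT} and~\ref{Poh} carry their idea over to \eqref{state}. The interior bound is $|\omega|\le\cc$.
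\item They conclude with Weinberger's $P$-function \cite{W}. We instead transplant the vorticity conformally, a device in the tradition of P\'olya and Schiffer \cite{PS}. The resulting functional is quadratic in the conformal map. The bound $|\omega|\le\cc$ gives its quadratic part a sign, and a Pohozaev identity removes its linear part. Hence every Lipschitz solution of \eqref{over} is the global minimizer.
\item The lens is due to Richardson. We rederive it because we need to know that it is embedded and Lipschitz. For the cavities we have no formula, and we reduce their construction to second order problems with a maximum principle.
\end{enumerate}
\end{rem}

\subsection{Serrin's theorem and disconnected bodies}
Parts (i) of our theorems are analogues of Serrin's theorem \cite{S}. That theorem was extended to Lipschitz domains by Figalli and Zhang \cite{FZ}, with a different proof in \cite{DZ}. A fourth order version in smooth bounded domains is due to Bennett \cite{Be}. In Serrin's problem a Lipschitz free boundary is automatically smooth \cite{DR}. For \eqref{over} the Lipschitz setting cannot be avoided: under the assumptions of either theorem, there is no solution of class $C^1$.

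Our argument uses the Riemann mapping theorem. It does not treat three dimensions, and it leaves the following question open.

\begin{conj}
The inequality in Theorem~\ref{main}(ii) also holds for disconnected compact sets.
\end{conj}

Section~2 proves Theorem~\ref{main}; its lemmas are stated so as to serve both problems. Section~3 constructs the cavities. The Appendix completes the proof of Theorem~\ref{main2}.

\section{Proof of Theorem~\ref{main}}
We write $z=re^{i\theta}$, $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$, $d(z)=\operatorname{dist}(z,K)$ and $\Omega_R=\Omega\cap B_R$. The radius $R$ is always large, and $o(1)$ refers to $R\to\infty$. We extend $\psi$ by zero to $K$. Until Proposition~\ref{verif}, $Q$ may be either \eqref{Qdrag} or \eqref{Qhole}, with any real $s,t$.

\begin{lem}\label{basic}
For every body $K$, problem \eqref{state} has exactly one solution. Near infinity,
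\begin{equation}\label{exp}
\psi=Q+\text{\rm an affine function}+\mathcal R,\qquad \mathcal R=O(\log r),\quad D^j\mathcal R=O(r^{-j})\ \ (j\ge1).
\end{equation}
If $h$ is harmonic in $\Omega$ and square integrable on bounded subsets of $\Omega$, then
\begin{equation}\label{green}
\int_{\Omega_R}h\omega=\int_{\partial B_R}(h\,\partial_r\psi-\psi\,\partial_rh).
\end{equation}
\end{lem}
\begin{proof}
Let $\mathcal D$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\Delta\phi\|_{L^2}=\|D^2\phi\|_{L^2}$. Since $|K|>0$, Poincar\'e's inequality embeds $\mathcal D$ in $W^{2,2}_{\rm loc}(\R^2)$. Let $\chi$ be smooth, zero on a large disk and one near infinity. Then $\Delta^2(\chi Q)\in C_c^\infty(\Omega)$, and the Riesz theorem gives a solution in $\chi Q+\mathcal D$.

For any solution, expand the biharmonic function $\psi-Q$ in a Fourier series in $\theta$ near infinity. The modes with square integrable Hessian are the affine functions, $\log r$, $r^{-n}e^{\pm in\theta}$ for $n\ge1$, and $r^{2-n}e^{\pm in\theta}$ for $n\ge2$. This gives \eqref{exp}.

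Take $\eta\in C_c^\infty(B_R)$ equal to one near $K$. By density $\int_\Omega h\Delta(\eta\psi)=0$, and Green's formula for $(1-\eta)\psi$ gives \eqref{green}.

Finally, let $\phi$ be the difference of two solutions. Formula \eqref{green} for $\phi$, with $h=\Delta\phi$, shows that $\Delta\phi=0$ almost everywhere in $\R^2$. Thus $\phi$ is an entire harmonic function vanishing on $K$, and so $\phi=0$.
\end{proof}

By \eqref{exp}, $\omega$ has a limit $\omega_\infty$ at infinity, and for both choices of $Q$,
\begin{equation}\label{decay}
\omega^2=\omega_\infty^2+O(r^{-2}),\qquad D\omega=O(r^{-2}),\qquad |D\omega||D\psi|=O(r^{-2}\log r).
\end{equation}
For a Lipschitz body, $N_*$ denotes the nontangential maximal function on $\partial K$, taken over truncated cones in $\Omega$.

\begin{lem}\label{NT}
Let $K$ be a Lipschitz body. Then $N_*(D^2\psi)\in L^2(\partial K)$, and $\omega$ has nontangential limits almost everywhere. If \eqref{over} holds, then
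$$\rho:=\cc^2-\omega^2\ge0\quad\text{in }\Omega,$$
with strict inequality unless $\omega$ is constant, and
\begin{equation}\label{layer}
\lim_{\varepsilon\to0}\frac1\varepsilon\int_{\{0<d<\varepsilon\}}\big(\rho+|D\omega||D\psi|\big)=0.
\end{equation}
\end{lem}
\begin{proof}
We use two known facts about a bounded Lipschitz domain $U\subset\R^2$ with connected boundary.
\begin{enumerate}[(a)]
\item Let $f_0,f_1,f_2\in W^{1,2}(\partial U)$ satisfy $df_0=f_1\,dx+f_2\,dy$ along $\partial U$. Then there is a biharmonic $\phi$ in $U$ such that $N_*(D^2\phi)\in L^2(\partial U)$ and $(\phi,D\phi)$ has boundary values $(f_0,f_1,f_2)$; see \cite{V,PV}.
\item A harmonic function $h$ in $U$ with $N_*(h)\in L^2(\partial U)$ has nontangential limits almost everywhere, and is their integral against harmonic measure; see \cite{D} and \cite[Chapter 1]{K}.
\end{enumerate}
Near a point of $\partial K$ choose coordinates in which $\Omega$ lies above a Lipschitz graph $\{y=\varphi(x)\}$, and let $U=\{|x|<\delta,\ \varphi(x)<y<\delta_0\}\subset\Omega$. For almost every small $\delta$, the restrictions of $\psi$ and $D\psi$ to the lines $x=\pm\delta$ are locally in $W^{1,2}$ and vanish just below the graph. The traces on the graph vanish too. So the traces of $(\psi,D\psi)$ on $\partial U$ are admissible in (a). The resulting $\phi$ lies in $W^{2,2}(U)$, and $\phi-\psi\in W^{2,2}_0(U)$ is biharmonic, hence zero. A finite covering gives $N_*(D^2\psi)\in L^2(\partial K)$.

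An inversion about an interior point of $K$ maps $\Omega\cup\{\infty\}$ onto a bounded Lipschitz domain, and $\omega$ is harmonic at infinity. Thus (b) gives the nontangential limits, and \eqref{over} gives $|\omega|\le\cc$. Strictness follows from the strong maximum principle.

In the coordinates above, for almost every $\xi$ on the graph and small $\tau>0$,
$$|D\psi(\xi+i\tau)|\le\tau N_*(D^2\psi)(\xi).$$
By the interior gradient estimate, $\tau|D\omega(\xi+i\tau)|$ is bounded, and it tends to zero with $\tau$ whenever $\omega$ has a nontangential limit at $\xi$. Hence the integrand in \eqref{layer} tends to zero along almost every vertical segment and is dominated there by $C(1+N_*(D^2\psi)(\xi))$. Dominated convergence proves \eqref{layer}.
\end{proof}

We next obtain two identities of Pohozaev type.

\begin{lem}\label{Poh}
Let $K$ be a Lipschitz body satisfying \eqref{over}. If $g$ is bounded and holomorphic in $\Omega$, with $g(\infty)=0$ and $g'\in L^2(\Omega)$, then
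\begin{equation}\label{orth}
\int_{\Omega_R}\rho\,g'=o(1).
\end{equation}
Moreover, with the angular integrals taken over $|z|=R$,
\begin{equation}\label{poh}
\cc^2|K|=\frac{R^2}2\int_0^{2\pi}\omega^2\,d\theta-4\re\int_0^{2\pi}z^2\,\partial\omega\,\partial\psi\,d\theta-\int_{\Omega_R}\omega^2.
\end{equation}
\end{lem}
\begin{proof}
Put $T=\partial\omega\,\partial\psi$. Then $\bar\partial T=\frac14\omega\,\partial\omega=-\frac18\partial\rho$, so every holomorphic $g$ satisfies
$$\rho g'=\partial(\rho g)+8\bar\partial(Tg).$$
Suppose that $g$ is bounded and $g'$ is integrable in $\Omega_R$. Multiply by $\min\{d/\varepsilon,1\}$, integrate by parts, and use \eqref{layer}. With $\nu=e^{i\theta}$ we get
$$\int_{\Omega_R}\rho g'=\frac12\int_{\partial B_R}(\rho\bar\nu+8T\nu)\,g.$$
The choice $g=z$ gives \eqref{poh}. If $g(\infty)=0$, then $g=O(r^{-1})$ and $\int_{\partial B_R}\bar\nu g=0$. So \eqref{orth} follows from \eqref{decay}.
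\end{proof}

Let $K_0$ be a Lipschitz body satisfying \eqref{over}, with associated $\Omega_0,\omega_0,\rho_0$, and let $K$ be any body. Both $\Omega_0\cup\{\infty\}$ and $\Omega\cup\{\infty\}$ are simply connected. After replacing $K$ by a homothetic body, we therefore have a conformal bijection
\begin{equation}\label{map}
f\colon\Omega_0\to\Omega,\qquad f(z)=z+g(z),\qquad g(\infty)=0.
\end{equation}
This replacement changes neither $a(K)/\sqrt{|K|}$ nor $\mathcal E(K)/|K|$. Define
$$w=\omega_0\circ f^{-1},\qquad h=\omega-w.$$
The function $w$ is bounded and harmonic in $\Omega$. Since $f^{-1}(z)=z+O(r^{-1})$, \eqref{decay} and \eqref{exp} give
\begin{equation}\label{hL2}
w=\omega_0+O(r^{-3})\ \text{ near infinity},\qquad h\in L^2(\Omega).
\end{equation}

\begin{lem}\label{trans}
In this situation,
$$\cc^2|K|+\int_{\Omega_R}w^2=\cc^2|K_0|+\int_{\Omega_0\cap B_R}\omega_0^2-\int_{\Omega_0}\rho_0|g'|^2+o(1).$$
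\end{lem}
\begin{proof}
The map $f$ sends bounded sets to bounded sets. Hence $g$ is bounded and $g'\in L^2(\Omega_0)$. Let $G_R$ be the region enclosed by $f(\partial B_R)$. If $g=\sum_{n\ge1}g_nz^{-n}$ near infinity, then
$$|G_R|=\pi R^2-\pi\sum_n n|g_n|^2R^{-2n}=|B_R|+o(1),\qquad |G_R\,\triangle\,B_R|=O(1).$$
As $w$ has a limit at infinity, it follows that
$$\int_{\Omega_R}(\cc^2-w^2)=\int_{\Omega\cap G_R}(\cc^2-w^2)+o(1)=\int_{\Omega_0\cap B_R}\rho_0|1+g'|^2+o(1).$$
Expand the square. The term linear in $g'$ is $o(1)$ by \eqref{orth}. Subtracting both sides from $\cc^2\pi R^2$ gives the claim.
\end{proof}

\begin{prop}\label{verif}
Let $Q$ be given by \eqref{Qdrag}, and let $K_0$ be a Lipschitz body satisfying \eqref{over}. Then $K_0$ minimizes $a(K)/\sqrt{|K|}$ among all bodies, and every minimizer is homothetic to $K_0$.
\end{prop}
\begin{proof}
For every body, $\omega=2r^{-1}\sin\theta+O(r^{-2})$, and this expansion may be differentiated. Inserting it and \eqref{radius} in \eqref{green} gives
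\begin{equation}\label{energy}
\int_{\Omega_R}\omega^2=4\pi\log\frac R{a(K)}+o(1).
\end{equation}
A harmonic function $h\in L^2(\Omega)$ satisfies $h=O(r^{-2})$ and $Dh=O(r^{-3})$. Hence \eqref{green} also gives
\begin{equation}\label{perp}
\int_{\Omega_R}h\omega=o(1).
\end{equation}

Apply \eqref{poh} to $K_0$. The first term on the right tends to $2\pi$. Since $z^2\partial\omega_0=-i+O(r^{-1})$, the second term is
$$2\int_0^{2\pi}\partial_y\psi_0\,d\theta+o(1)=4\pi\log\frac R{a(K_0)}+o(1).$$
It cancels the third term by \eqref{energy}. Thus
\begin{equation}\label{volume}
\cc^2|K_0|=2\pi.
\end{equation}

Normalize $K$ as in \eqref{map}. By \eqref{hL2} and \eqref{perp},
$$\int_{\Omega_R}w^2=\int_{\Omega_R}\omega^2+\int_\Omega h^2+o(1).$$
Put $\mu=|K|/|K_0|$. Lemma~\ref{trans}, \eqref{energy} and \eqref{volume} now yield
$$4\pi\log\frac{a(K)/\sqrt{|K|}}{a(K_0)/\sqrt{|K_0|}}=2\pi(\mu-1-\log\mu)+\int_\Omega h^2+\int_{\Omega_0}\rho_0|g'|^2.$$
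All three terms are nonnegative. Since $\omega_0$ is not constant, $\rho_0>0$. So equality forces $g=0$, that is, $K=K_0$.
\end{proof}

It remains to produce one solution. The next lemma is used for both theorems.

\begin{lem}\label{hodo}
Let $K$ be a Lipschitz body bounded by finitely many smooth open arcs and their endpoints. Let $F,M$ be holomorphic in $\Omega$ and smooth up to these arcs, and suppose that
$$\omega:=\im F\qquad\text{and}\qquad q:=\frac{F'}{2i}(\bar z-M)$$
are bounded. Assume that on each arc $F'\ne0$, that $\omega\equiv1$ or $\omega\equiv-1$, and that
\begin{equation}\label{RH}
M=\bar z+2i\omega\big/\overline{F'}.
\end{equation}
Then there is a real $\psi\in W^{2,\infty}_{\rm loc}(\R^2)$ which vanishes on $K$ and satisfies $\Delta\psi=\omega$ and $4\partial^2\psi=q$ in $\Omega$.
\end{lem}
\begin{proof}
Since $\bar\partial q=F'/2i=\partial\omega$, the form $q\,dz+\omega\,d\bar z$ is closed in $\Omega$. Along each arc, $F'dz$ is real and $q=-\omega F'/\overline{F'}$, so the tangential part of the form vanishes. Its extension by zero is thus a bounded closed form away from finitely many points, hence on $\R^2$. It equals $4\,dG$ for a Lipschitz function $G$ vanishing on $K$. As $\bar\partial G$ is real, the real form $G\,dz+\bar G\,d\bar z$ is closed. Take $\psi$ to be its primitive vanishing on $K$.
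\end{proof}

Such a $\psi$ satisfies the first two conditions in \eqref{state}, and \eqref{over} with $\cc=1$.

\begin{prop}\label{exist}
The set $K_*$ is a Lipschitz body with two corners of interior angle $2\pi-2\lambda_1$. It satisfies \eqref{over} for $Q=y\log|z|$.
\end{prop}
\begin{proof}
We use $F=p+i\omega$ as the independent variable in the strip $S=\{|\omega|<1\}$. Let $n(k)=1-(1+2k)e^{-2k}$, so that $n(-k)=n(k)+2\Lambda(k)$. Define
$$Z(F)=-\frac1F-\int_0^\infty\frac{n(k)}{\Lambda(k)}\sin kF\,dk,\qquad
M(F)=-Z(F)-\int_0^\infty\frac{4k^2}{\Lambda(k)}\sin kF\,dk.$$
These functions are odd, real on the real axis, and holomorphic in $\{|\omega|<2\}\setminus\{0\}$. By the Riemann--Lebesgue lemma, $Z'$ and $M'$ tend to zero as $|p|\to\infty$, uniformly in $\overline S$.

\emph{Step 1: the boundary curve.} For $0<\omega<2$ we have $F^{-2}=-\int_0^\infty ke^{ikF}dk$, and therefore
\begin{equation}\label{fourier}
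Z'(F)=-\int_\R\frac{k\,n(-k)}{2\Lambda(k)}e^{ikF}\,dk.
\end{equation}
In particular,
$$Z'(p+i)=-\int_\R(A+kB)e^{ikp}\,dk,\qquad A=\frac{k^2\sinh k}{\Lambda(k)},\quad B=\frac{k\cosh k-\sinh k}{\Lambda(k)}=\frac{\Lambda(k/2)}{\Lambda(k)}.$$
Here $A$ and $B$ are even. Also $\re Z(i)=0$, and $\im Z(p+i)\to0$ as $|p|\to\infty$. Thus $Z(p\pm i)=X(p)\pm iY(p)$, with $X,Y$ as in \eqref{lens}.

The product formulas for $\sin$ and for the Bessel function $J_{3/2}$ give
$$A=\frac38\prod_{j\ge1}\frac{1+k^2/(j\pi)^2}{1+k^2/\lambda_j^2},\qquad
B=\frac18\prod_{j\ge1}\frac{1+k^2/(2\lambda_j)^2}{1+k^2/\lambda_j^2}.$$
Since $\lambda_j<j\pi$, each factor has the form $\vartheta+(1-\vartheta)(1+k^2/\lambda_j^2)^{-1}$ with $0<\vartheta<1$. This is the characteristic function of a mixture of a Dirac mass and a two-sided exponential density. By L\'evy's continuity theorem, the Fourier transforms of $A$ and $B$ are nonnegative. Splitting off the first factor shows that they are strictly positive. Hence
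$$X'<0\quad\text{and}\quad Y>0\quad\text{on }\R.$$

\emph{Step 2: corners and univalence.} Fix $\lambda\in(\lambda_1,\lambda_2)$ and move the contour in \eqref{fourier} to $\im k=\lambda$. Using $\Lambda'(k)=4k\sinh2k$ and $n(-i\lambda_1)=1-\sec2\lambda_1$, we find, for $\omega=1$ and $p\to+\infty$,
\begin{equation}\label{corner}
Z'(F)=C_*e^{-\lambda_1F}+O(e^{-\lambda p}),\qquad C_*=\frac{\pi(\sec2\lambda_1-1)}{4\sin2\lambda_1}>0.
\end{equation}
By conjugation this holds for $\omega=-1$, and then for $|\omega|\le1$ by the Phragm\'en--Lindel\"of principle. The end $p\to-\infty$ is symmetric.

So $Z$ maps the boundary of $S$, with its two ends added, homeomorphically onto a clockwise Jordan curve. This curve is piecewise $C^1$, with two corners of exterior angle $2\lambda_1\in(\pi,2\pi)$. It therefore bounds a Lipschitz body, which is $K_*$. As $Z$ has one simple pole, the argument principle shows that it maps $S\setminus\{0\}$ conformally onto the exterior of $K_*$.

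\emph{Step 3: the boundary condition.} On $\omega=1$, relation \eqref{RH} reads
$$M+Z=2X+2i\overline{Z'}.$$
The $p$-derivative of the left side is $-\int_\R 2k^3e^{-k}\Lambda(k)^{-1}e^{ikp}dk$. That of the right side is $\int_\R(-2A+2kA-2k^2B)e^{ikp}dk$. The integrands agree, so the two sides differ by a constant. For each side, the sum of its values at $p$ and $-p$ tends to zero as $p\to\infty$, because $M,Z$ are odd and $M',Z'\to0$. Hence the constant is zero. Conjugation gives \eqref{RH} on $\omega=-1$.

Let $z_+$ be the limit of $Z$ as $p\to+\infty$. By \eqref{RH} and \eqref{corner}, $M-\bar z_+=O(e^{-\lambda_1p})$ on $\partial S$, and so in $S$ by Phragm\'en--Lindel\"of. Thus $q=(\bar Z-M)/(2iZ')$ is bounded at both ends. Regarded as functions of $z=Z(F)$ near infinity, $F=-z^{-1}+O(r^{-3})$ and $M=-z+O(r^{-1})$. Therefore
$$2\omega=\frac{2y}{r^2}+O(r^{-3})=\Delta Q+O(r^{-3}),\qquad 2q=\frac{z+\bar z}{iz^2}+O(r^{-3})=4\partial^2Q+O(r^{-3}).$$
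If $\psi$ is given by Lemma~\ref{hodo}, then $2\psi$ solves \eqref{state} and satisfies \eqref{over} with $\cc=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{verif} and~\ref{exist} give (ii). A Lipschitz body satisfying \eqref{over} is a minimizer by Proposition~\ref{verif}, and so is homothetic to $K_*$. Conversely, \eqref{over} is preserved by homotheties, with a rescaled constant.
\end{proof}

\section{Preliminaries for the elastic case}
Fix $s\in(-1,1)$, and let $\alpha=\frac\pi4(1+s)$ and $E=\{|\zeta|>1\}$. We call the four points $\pm e^{\pm i\alpha}$ \emph{vertices}. Let $\Gamma_+=\{\pm e^{i\theta}:|\theta|<\alpha\}$, and let $\Gamma_-$ be the union of the other two open arcs of $\partial E$.

Let $\omega$ be the bounded harmonic function in $E$ equal to $\pm1$ on $\Gamma_\pm$. Then $\omega(\infty)=s$. Let $F=p+i\omega$ be holomorphic in $E$ with $F(\infty)=is$. As a function of $\zeta^{-2}$, $F$ maps the unit disk conformally onto $S$. Hence $F'$ does not vanish in $E\cup\Gamma_+\cup\Gamma_-$, and $\zeta^3F'$ has a nonzero limit at infinity.

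We use $(p,\omega)$ as local coordinates and write $\partial_F=(F')^{-1}\partial_\zeta$. A neighborhood of a vertex corresponds to a half-strip $\{\pm p>p_0\}\cap S$. Under reflection in either coordinate axis, $\omega$ is even and $p$ is odd.

Let $\mathcal H_\pm$ be the space of real harmonic functions $u$ in $E$, smooth up to $\Gamma_+\cup\Gamma_-$, such that
$$u(-\zeta)=-u(\zeta),\qquad |u|\le C|\zeta|,\qquad u=0\ \text{ on }\Gamma_\mp,\qquad \pm2\partial_\omega u=u\ \text{ on }\Gamma_\pm.$$
Such a $u$ extends harmonically across the arcs, by reflection of $u$ or of $\pm2\partial_\omega u-u$. At infinity, $u=\ell+O(|\zeta|^{-1})$ for a real linear function $\ell$, which we call its \emph{linear part}. The positive harmonic function $m=1\pm\omega$ satisfies the same boundary conditions as $u$.

\begin{lem}\label{robin}
For either sign and every $\ell$, there is exactly one $u\in\mathcal H_\pm$ with linear part $\ell$. It depends continuously on $s$, locally uniformly in $E$. Near each vertex,
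\begin{equation}\label{series}
u=a_0m+\sum_{j\ge1}a_je^{-\lambda_j|p|}\sin\lambda_jm.
\end{equation}
In particular, $v=u/m$ extends continuously to $\overline E$.
\end{lem}
\begin{proof}
On $(0,2)$, the operator $-d^2/dm^2$ with boundary conditions $\varphi(0)=0$ and $2\varphi'(2)=\varphi(2)$ has the complete system of eigenfunctions $m$ and $\sin\lambda_jm$, $j\geq1$. Any $u\in\mathcal H_\pm$ is bounded near a vertex, so separation of variables gives \eqref{series}.

The quotient $v$ solves $\operatorname{div}(m^2Dv)=0$. Its flux vanishes on the arcs and decays exponentially in $|p|$ at the vertices. Hence
\begin{equation}\label{weakv}
\int_Em^2Dv\cdot D\varphi=0
\end{equation}
for every bounded $\varphi$ with bounded support and $\int m^2|D\varphi|^2<\infty$ which is locally Lipschitz up to the arcs. If $\ell=0$, then $v=O(|\zeta|^{-1})$ and we may also take $\varphi=v$. Then $v$ is constant, and being odd it is zero. This proves uniqueness.

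For existence, consider the Hilbert space of odd functions in $W^{1,2}_{\rm loc}(E)$ with finite norm $\|mD\varphi\|_{L^2(E)}$. Let $\chi$ be a smooth radial function, zero near $\partial E$ and one near infinity. Poincar\'e's inequality on an annulus and the Riesz theorem give an element $\tilde v$ of this space with
\begin{equation}\label{riesz}
\int_Em^2D\tilde v\cdot D\varphi=\int_Em\varphi\,\Delta(\chi\ell)\qquad\text{for all }\varphi\in C_c^\infty(\R^2).
\end{equation}
(For even $\varphi$ both sides vanish.) Thus $u=\chi\ell+m\tilde v$ is harmonic. As $\tilde v$ has finite energy, its singularity at infinity is removable, and so $\tilde v=O(|\zeta|^{-1})$.

Near $\partial E$, regard $\tilde v$ as a function of $(p,\xi)\in\R\times\R^3$, with $|\xi|=m<2$. The equation then says that $\tilde v$ is harmonic in these four variables off the axis $\xi=0$, with a Neumann condition on $|\xi|=2$. Its Dirichlet integral is finite and the axis has zero capacity. So $\tilde v$ is smooth up to both kinds of arc. Separation of variables and the finite energy show that it is bounded near the vertices. Hence $u\in\mathcal H_\pm$.

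Finally, let $s_n\to s$. The corresponding $\tilde v_n$ have bounded energies, and $m_n\to m$ boundedly and locally uniformly in $E$. Along a subsequence, $\tilde v_n\to\tilde v$ locally uniformly and $m_nD\tilde v_n\rightharpoonup mD\tilde v$ in $L^2(E)$. The limit is odd, has finite energy and satisfies \eqref{riesz}. These are the only properties used above, so uniqueness identifies it.
\end{proof}

Let $u_1^\pm,u_2^\pm\in\mathcal H_\pm$ have linear parts $\re\zeta$ and $\im\zeta$ respectively, and put $v_j^\pm=u_j^\pm/(1\pm\omega)$. By uniqueness, these functions have the same reflection symmetries as their linear parts.

\begin{lem}\label{mono}
The functions $v_1^\pm(e^{i\theta})$ are strictly decreasing on $[0,\pi]$, and the functions $v_2^\pm(e^{i\theta})$ are strictly increasing on $[-\frac\pi2,\frac\pi2]$. Moreover, $\partial_\theta v_1^-(i)\neq0$ and $\partial_\theta v_2^+(1)\neq0$.
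\end{lem}
\begin{proof}
We treat $v=v_1^\pm$ and $u=u_1^\pm$. The other case follows by exchanging the axes. For $b\in\R$, no component $U$ of $\{v>b\}$ or $\{v<b\}$ in $E$ is bounded. Otherwise \eqref{weakv} with $\varphi=(v-b)\mathbf 1_U$ would give $v\equiv b$ in $U$.

Near infinity, $Dv=D(\re\zeta)/m(\infty)+O(|\zeta|^{-2})$. So on a large circle $|\zeta|=R$, the set $\{v>b\}$ is an arc containing $R$, and $\{v<b\}$ is an arc containing $-R$. Suppose that
$$v(e^{i\theta_1})<b<v(e^{i\theta_2})\quad\text{for some }0<\theta_1<\theta_2<\pi.$$
Then the annulus $\{1\le|\zeta|\le R\}$ contains a path from $e^{i\theta_2}$ to $R$ on which $v>b$, and a path from $e^{i\theta_1}$ to $-R$ on which $v<b$. Since $v(\bar\zeta)=v(\zeta)$, we may reflect both paths into the closed upper half-annulus. Their endpoints alternate on its boundary, so they meet. This is impossible, and hence $v(e^{i\theta})$ is nonincreasing.

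If $v=b$ on a subarc, then $u-bm$ has zero Cauchy data there and vanishes identically. This contradicts the growth of $u$, so the monotonicity is strict.

The function $v$ vanishes on the imaginary axis and is positive for large $\zeta$ in the right half-plane. As $\{v<0\}$ has no bounded component, $u$ is nonnegative, hence positive, in $E\cap\{\re\zeta>0\}$. Now let $u=u_1^-$. At $\zeta=i$, oddness in $p$ and the boundary condition give
$$u=u_\omega=u_{\omega\omega}=u_{pp}=0,\qquad -2u_{p\omega}=u_p.$$
By Serrin's corner lemma \cite[Lemma 1]{S}, a positive harmonic function in a right angle cannot vanish at the corner together with all its first and second derivatives. Thus $u_p(i)\neq0$.
\end{proof}

\begin{prop}\label{cavity}
There is a continuous function $t\colon(-1,1)\to(-1,1)$ with the following property. For each $s$ there is a Lipschitz body, with the geometry described in Theorem~\ref{main2}, which satisfies \eqref{over} with $\cc=1$ for the load $(s,t(s))$.
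\end{prop}
\begin{proof}
Write $u_1=u_1^+$ and $u_2=u_2^-$. Let $f_1,f_2$ be the odd holomorphic functions in $E$ with $\im f_1=u_1$ and $\re f_2=u_2$. Their leading terms at infinity are $i\zeta$ and $-i\zeta$, so $f_1+f_2=O(|\zeta|^{-1})$. Define
$$Z=\partial_F(f_1+f_2),\qquad M=\partial_F(f_1-f_2)-2i\,\partial_FZ.$$
In this proof $X$ and $Y$ denote the real and imaginary parts of $Z$, so that
$$X=\partial_\omega u_1+\partial_pu_2,\qquad Y=\partial_pu_1-\partial_\omega u_2.$$
They have the reflection symmetries of $\re\zeta$ and $\im\zeta$. Therefore $Z=\gamma\zeta+O(|\zeta|^{-1})$ with $\gamma$ real. By Lemma~\ref{robin}, $\gamma$ is continuous in $s$. Near a vertex at which $p\to+\infty$, \eqref{series} gives
\begin{equation}\label{Zseries}
Z=c_0+\sum_{j\ge1}c_je^{-\lambda_jF}.
\end{equation}
The other vertices are symmetric. In particular, $Z$ is continuous on $\overline E$.

\emph{Step 1: univalence.} The function $2Y-u_2=2\partial_pu_1-(2\partial_\omega+1)u_2$ vanishes on $\Gamma_-$. On $\Gamma_+$ we have $(2\partial_\omega-1)u_1=u_2=0$, and hence
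$$(2\partial_\omega-1)(2Y-u_2)=-(4\partial_\omega^2-1)u_2=(4\partial_p^2+1)u_2=0.$$
Thus $2Y-u_2\in\mathcal H_+$. In the same way, $2X-u_1=(2\partial_\omega-1)u_1+2\partial_pu_2\in\mathcal H_-$. Put $\kappa=2\gamma-1$. Comparing linear parts gives $2Y-u_2=\kappa u_2^+$ and $2X-u_1=\kappa u_1^-$. Consequently
\begin{equation}\label{sides}
Z=v_1^++i\kappa v_2^+\ \text{ on }\Gamma_+,\qquad Z=\kappa v_1^-+iv_2^-\ \text{ on }\Gamma_-.
\end{equation}
By Lemma~\ref{mono}, $v_1^\pm(e^{i\alpha})>v_1^\pm(i)=0$. Continuity of $Z$ at $e^{i\alpha}$ therefore forces $\kappa>0$.

As $\theta$ runs from $0$ to $\frac\pi2$, it follows that $X(e^{i\theta})$ decreases strictly to zero and $Y(e^{i\theta})$ increases strictly from zero. By symmetry, $Z(e^{i\theta})$ is a counterclockwise Jordan curve. Let $K$ be the body it bounds. Since $\gamma>0$, the argument principle shows that $Z$ maps $E$ conformally onto the exterior of $K$.

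\emph{Step 2: regularity.} We claim that $\partial_\theta Z\ne0$ on the open arcs. At their midpoints this follows from \eqref{sides} and Lemma~\ref{mono}. Near any other point, $X$ and $Y$ are both monotone. There $\partial_\theta Z=0$ would imply $\partial_\theta^2Z=0$. The holomorphic extension of $Z$ would then have local degree at least three, contradicting injectivity in $E$.

Let $c_j$ be the first nonzero coefficient in \eqref{Zseries} with $j\geq1$. The image of the half-strip is asymptotically a sector of opening $2\lambda_j$. Since $2\lambda_2>2\pi$, injectivity forces $j=1$. So $\partial K$ is piecewise $C^1$, with four corners of exterior angle $2\lambda_1$, and $K$ is Lipschitz.

\emph{Step 3: the boundary condition and the load.} The definitions give
\begin{equation}\label{MZ}
M-\bar Z=2i\,\partial_p(u_1+iu_2-Z).
\end{equation}
On $\Gamma_+$ we have $u_1=2X$ and $u_2=0$. On $\Gamma_-$ we have $u_1=0$ and $u_2=2Y$. In both cases $u_1+iu_2-Z=\omega\bar Z$. So \eqref{MZ} is \eqref{RH} in the variable $z=Z(\zeta)$. The function $q$ of Lemma~\ref{hodo} is
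$$q=\frac{\bar Z-M}{2i\,\partial_FZ}=1-\frac{\partial_p(u_1+iu_2)}{\partial_FZ}.$$
It is bounded near the vertices, by \eqref{series} and $c_1\ne0$. Near infinity $u_1+iu_2=\zeta+O(|\zeta|^{-1})$, and so
$$\omega=s+O(|z|^{-2}),\qquad q=t+O(|z|^{-2}),\qquad t:=1-\frac1\gamma=\frac{\kappa-1}{\kappa+1}\in(-1,1).$$
For \eqref{Qhole} we have $\Delta Q=s$ and $4\partial^2Q=t$. Hence the function $\psi$ of Lemma~\ref{hodo} solves \eqref{state}, and $t$ is continuous in $s$ because $\gamma$ is.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{main2}}
Here $Q$ is given by \eqref{Qhole}. We first prove the counterpart of Proposition~\ref{verif}.

\begin{prop}\label{verif2}
Let $s,t\in\R$, and let $K_0$ be a Lipschitz body satisfying \eqref{over}. Then $\mathcal E(K_0)=\cc^2|K_0|$. For every body $K$, normalized as in \eqref{map},
\begin{equation}\label{deficit}
\mathcal E(K)-\cc^2|K|=\int_\Omega h^2+\int_{\Omega_0}\rho_0|g'|^2.
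\end{equation}
\end{prop}
\begin{proof}
A real harmonic function $h\in L^2(\Omega)$ has an expansion $h=\re(b(h)z^{-2})+O(r^{-3})$. By \eqref{exp} and \eqref{green},
\begin{equation}\label{perp2}
\int_{\Omega_R}h\omega=\pi t\re b(h)+o(1).
\end{equation}
Put $b_K=b(\omega-s)$. Since $\omega^2=s^2+2\omega(\omega-s)-(\omega-s)^2$, \eqref{perp2} gives
\begin{equation}\label{energy2}
\int_{\Omega_R}\omega^2=\pi s^2R^2-\mathcal E(K)+2\pi t\re b_K+o(1).
\end{equation}

Apply \eqref{poh} to $K_0$. As $\omega_0-s=O(r^{-2})$ has zero mean on large circles, the first term on the right is $\pi s^2R^2+o(1)$. Moreover,
$$z^2\,\partial\omega_0\,\partial\psi_0=-\frac{b_{K_0}}4\Big(s\frac{\bar z}z+t\Big)+O(r^{-1}),$$
so the second term is $2\pi t\re b_{K_0}+o(1)$. With \eqref{energy2}, this gives $\cc^2|K_0|=\mathcal E(K_0)$.

Now let $h=\omega-w$. By \eqref{hL2}, $b(h)=b_K-b_{K_0}$. Expanding $w^2=(\omega-h)^2$ and using \eqref{perp2} and \eqref{energy2}, we obtain
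$$\int_{\Omega_R}w^2=\pi s^2R^2-\mathcal E(K)+2\pi t\re b_{K_0}+\int_\Omega h^2+o(1).$$
Insert this, and \eqref{energy2} for $K_0$, in Lemma~\ref{trans}. The result is \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We first show that Proposition~\ref{cavity} covers every load with $|s|<|t|$. For a load $(s,0)$, the unit disk has $\psi=\frac s4(r^2-1-2\log r)$, and so $\mathcal E(K)/|K|=s^2$. If $t(s)=0$ for some $s\in(-1,1)$, this would contradict \eqref{deficit} with $\cc=1$.

Thus $s\mapsto s/|t(s)|$ is continuous on $(-1,1)$. It has the sign of $s$ and modulus at least $|s|$, so it takes every value in $(-1,1)$. Multiplying the load by a positive constant only rescales $\psi$ and $\cc$. Rotating the body by $\frac\pi2$ changes the sign of $t$. Hence, for each load with $|s|<|t|$, there is a body $K_{s,t}$ with the stated geometry which satisfies \eqref{over}.

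Fix such a load. For every body $K$, we have $D^2(\psi-Q)\in L^2(\R^2)$, and $4\partial^2(\psi-Q)=-t$ almost everywhere on $K$. Plancherel's theorem gives the classical bound
$$\mathcal E(K)=\int_{\R^2}|\Delta(\psi-Q)|^2=\int_{\R^2}|4\partial^2(\psi-Q)|^2\ge t^2|K|>s^2|K|.$$
So $\omega$ is never constant in $\Omega$.

Let $K_0$ be any Lipschitz body satisfying \eqref{over}. Then $\rho_0>0$ by Lemma~\ref{NT}. By Proposition~\ref{verif2}, $K_0$ minimizes $\mathcal E(K)/|K|$, and every minimizer is homothetic to $K_0$. Taking $K_0=K_{s,t}$ proves (ii). Any other $K_0$ is then homothetic to $K_{s,t}$. Since \eqref{over} is preserved by homotheties, this proves (i).
\end{proof}

\end{document}
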